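\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{df}{Definition}[subsection]
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{prop}[df]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[df]{Remark}
\newtheorem{eg}[df]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\age}{\operatorname{age}}

\begin{document}

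\begin{center}
{\Large On the non-unirationality of the Hurwitz spaces\\ of finite $p$-groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For a finite group $G$, we study the Hurwitz spaces of connected $G$-covers of the projective line, allowing any number of branch points and any ramification type.
Unirational components of these spaces are a main source of regular Galois realizations.
We show that, for every prime number $p$, there are $p$-groups of nilpotency class two for which no component is unirational, or even rationally connected.
This is deduced from a theorem on elementary abelian covers whose decomposition groups at the branch points are cyclic.
Over the function field of a rationally connected variety, the branch points of such a cover of large rank are algebraically dependent.
\end{abstract}

\section{Introduction}

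Let $G$ be a finite group.
A $G$-cover is a connected Galois cover of $\PP^1$ together with an identification of its Galois group with $G$.
The $G$-covers with $r$ unordered branch points have a coarse moduli space, the Hurwitz space $\mathcal{H}_r(G)$, which is finite and \'etale over the space of $r$-element subsets of $\PP^1$.
We call an irreducible component over $\C$ of any $\mathcal{H}_r(G)$ a \emph{Hurwitz variety} of $G$.
Fried and V\"olklein \cite{FV} showed that a group $G$ with trivial center is the Galois group of a regular extension of $\Q(t)$ exactly when some $\mathcal{H}_r(G)$ has a rational point.
The most direct way to find such a point is to find a component that is unirational over $\Q$.
One is free to choose both $r$ and the ramification type, and a single good choice is enough.
See D\`ebes \cite{Debes} for a survey.

Good choices are known for many groups.
Every Hurwitz variety of an abelian group is open in a product of projective spaces.
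A Hurwitz variety with three branch points is an orbit of ${\rm PGL}_2$, and this underlies the rigidity method.
The method of braid orbits of genus zero gives further examples (see Malle and Matzat \cite{MM}).
The spaces of simply branched covers of degree at most five are unirational in every genus (see Arbarello and Cornalba \cite{AC}).

There are also negative results.
The theorem of Harris and Mumford \cite{HM} shows that the space of simply branched covers of large odd genus is not unirational when the degree is large compared with the genus.
Farkas and Mullane \cite{FM} studied the Kodaira dimension of such spaces.
These results concern particular ramification types, and the symmetric groups involved have other Hurwitz varieties that are unirational.

This leaves the basic question about the reach of the method: does every finite group have at least one unirational Hurwitz variety?
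The question is of particular interest for $p$-groups.
They are Galois groups over $\Q$, but it is not known whether all of them occur regularly (see Serre \cite{Serre}).
We know of no example in the literature of a finite group without a unirational Hurwitz variety.
The difficulty is that one must treat all ramification types, however unequal the multiplicities of the conjugacy classes.
Moreover, the Kodaira dimension cannot decide the matter for a $p$-group: branch points with central inertia move freely, so many of its Hurwitz varieties are uniruled even modulo ${\rm PGL}_2$.

We answer the question in the negative, with $p$-groups of class two for every $p$ (Theorem~\ref{thm group} and Corollary~\ref{cor class two}).
The obstruction is already visible in an abelian quotient of the cover, through the condition that a central extension imposes on decomposition groups (Theorem~\ref{thm scholz}).
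The results are unconditional.

\subsection{Main theorems}

Let $p$ be a prime number, possibly $2$, and let $K$ be a field containing $\C$.

\begin{df}
A \emph{Scholz cover of rank $d$} over $K$ is a Galois cover $Y\to\PP^1_K$ with group isomorphic to $(\Z/p\Z)^d$, where $Y$ is a smooth, projective, geometrically connected curve, such that the decomposition group at every branch point equals the inertia group.
\end{df}

Equivalently, all points of $Y$ above a branch point $z\in\PP^1(\Kb)$ are rational over $K(z)$.
This is the analogue for function fields of the condition in the Scholz--Reichardt construction of $p$-extensions of $\Q$ (see \cite[Chapter 2]{Serre}).

For a complex variety $X$, let ${\rm mrc}(X)$ denote the dimension of the base of the maximal rationally connected fibration of a smooth projective model of $X$.
Thus ${\rm mrc}(X)=0$ if and only if $X$ is rationally connected, which is the case if $X$ is unirational.

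\begin{thm}\label{thm scholz}
Let $X$ be a smooth projective complex variety with function field $K$.
Suppose that there is a Scholz cover of rank $d\ge 600$ over $K$ whose branch points lie in $\Kb$ and are algebraically independent over $\C$.
Then ${\rm mrc}(X)\ge d-202$.
\end{thm}

For Hurwitz spaces this has the following consequence.

\begin{thm}\label{thm group}
Let $G$ be a finite group with a surjection $\pi\colon G\to(\Z/p\Z)^d$, where $d\ge600$, under which every abelian subgroup of $G$ has cyclic image.
Then every Hurwitz variety $H$ of $G$ satisfies ${\rm mrc}(H)\ge d-202$.
In particular, $H$ is neither unirational nor rationally connected.
\end{thm}

\begin{cor}\label{cor class two}
For every prime number $p$, there is a group of order $p^{1200}$ and nilpotency class two that has no rationally connected Hurwitz variety.
\end{cor}

\begin{rem}
The class in Corollary~\ref{cor class two} is the least possible.
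The hypothesis of Theorem~\ref{thm group} holds for most class two groups with a large commutator subgroup (Example~\ref{eg generic}).
It passes from $G$ to every finite group that has $G$ as a quotient, for instance to the centerless group $S_3\wr G$.
The reduced spaces $H/{\rm PGL}_2$ are not rationally connected either, since otherwise $H$ would be by \cite{GHS}.
\end{rem}

\begin{rem}
We have not tried to optimize the constant $600$.
Theorem~\ref{thm scholz} has no analogue for $d=2$ (Example~\ref{eg rank two}).
Our results do not give a counterexample to the regular inverse Galois problem.
Indeed, nilpotent groups of class two are semiabelian, and hence regular over $\Q$ (see \cite[Chapter IV]{MM}).
What the theorems show is that, for the groups above, no family of realizations with a rational parameter space contains a general cover of its topological type.
\end{rem}

\subsection{Organization of the paper}

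In \S\ref{sec prelim} we deduce Theorem~\ref{thm group} from Theorem~\ref{thm scholz}, and reduce the latter to a statement about rational curves in two cases, which we call balanced and concentrated.
We also describe how the branch points can degenerate along a divisor of $X$.
The two cases are treated in \S\ref{sec balanced} and \S\ref{sec concentrated}.
In each of them we construct a subbundle of $\Omega_X$ whose degree on a general rational curve is positive unless the moduli of the relevant branch points are constant.
The groups in Corollary~\ref{cor class two} are given in \S\ref{sec examples}.

Three of the techniques are borrowed.
The use of ages in \S\ref{subsec local} goes back to Reid and Tai, and was applied to moduli of curves in \cite{HM}.
Weighting the boundary relations on $\Mb_{0,n}$ by quadratic forms appears in Fedorchuk \cite{Fed}.
The contribution of the Hodge class to the canonical class of a universal Jacobian is familiar from the birational geometry of such spaces (see, for example, Farkas and Verra \cite{FVe}).

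\section{Preliminaries and the deduction of Theorem \ref{thm group}}\label{sec prelim}

\subsection{Notation}

Differentials are taken over $\C$ unless another base is indicated.
We use the following facts about a smooth projective complex variety $X$ (see Koll\'ar \cite[II.3, IV.3 and IV.5]{Kollar}).
A general fiber $F$ of its maximal rationally connected fibration is smooth, projective and rationally connected, and has trivial normal bundle.
If $\dim F>0$, then two general points of $F$ lie on a curve $f\colon\PP^1\to F$ with $f^*T_F$ ample, and $f$ can be chosen to avoid a given closed subset of codimension at least two in $F$.
For such a curve $f^*T_X$ is globally generated.

Suppose that a linear map of finite order has eigenvalues $e^{2\pi i a_1},\dots,e^{2\pi i a_n}$ with $0\le a_j<1$.
Its \emph{age} is $\sum a_j$.
The age is nonnegative and additive in exact sequences.
If the map cyclically permutes $h$ direct summands, each of dimension $u$, then its eigenvalues on their sum form $u$ cosets of the group of $h$th roots of unity.
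In that case
\begin{equation}\label{eq induced}
\age\ge u(h-1)/2.
\end{equation}

\subsection{Divisor classes on the space of stable pointed rational curves}

Let $Z$ be a set of $b\ge4$ elements, and let $\Mb_{0,Z}$ be the moduli space of stable curves of genus zero marked by $Z$.
Its interior $M_{0,Z}$ is affine.
Its boundary divisors $\delta_I$ correspond to the partitions $Z=I\sqcup I^c$ with $2\le|I|\le b/2$.
In sums over $I$, each partition is counted once.
Let $\psi_z$ be the cotangent class at $z\in Z$, and put $\psi=\sum\psi_z$ and $\delta=\sum\delta_I$.
We use the standard relations
\begin{equation}\label{eq standard}
c_1\bigl(\Omega_{\Mb_{0,Z}}(\log\delta)\bigr)=\psi-\delta,
\qquad
\psi_z+\psi_{z'}=\sum_{I\text{ separates }z,z'}\delta_I\quad(z\ne z'),
\end{equation}
and the fact that each $\psi_z$ is nef (see \cite{ACG}).

\begin{lem}\label{lem relations}
Put $\ell(j)=j(b-j)/(b-1)$.
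Then $\psi=\sum_I\ell(|I|)\delta_I$.
Moreover, if $(\alpha_z)_{z\in Z}$ are vectors in a Euclidean space with sum zero, then
$$
\sum_z|\alpha_z|^2\psi_z=\sum_I\Bigl|\sum_{z\in I}\alpha_z\Bigr|^2\delta_I .
$$
\end{lem}

\begin{proof}
Sum the second relation in (\ref{eq standard}) over all unordered pairs $\{z,z'\}$, first with weight $1$ and then with weight $-\alpha_z\cdot\alpha_{z'}$.
\end{proof}

The function $\ell$ is increasing on $[2,b/2]$.
For $b\ge400$ and $j$ in this interval, we have
\begin{equation}\label{eq ell}
\ell(j)\ge0.96\,j\ \ (j\le15),\qquad
\ell(j)>15\ \ (j\ge16),\qquad
\ell(j)>43\ \ (j\ge b/8).
\end{equation}

\subsection{Commuting elements and decomposition groups}

We show that Theorem~\ref{thm scholz} implies Theorem~\ref{thm group}.
Let $H$ be a Hurwitz variety of $G$ and put $K=\C(H)$.
The generic point of $H$ defines a $G$-cover over $\Kb$ whose isomorphism class is fixed by $\Gal(\Kb/K)$.
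Its branch points are algebraically independent, because $H$ dominates the space of branch sets.
Let $P\subset\PP^1_K$ be their complement, and let $\varphi\colon\pi_1(P_{\Kb})\to G$ be the monodromy.

For each $\gamma\in\pi_1(P)$ there is an element $g_\gamma\in G$, unique modulo the center, such that
$$
\varphi(\gamma x\gamma^{-1})=g_\gamma\,\varphi(x)\,g_\gamma^{-1}\qquad(x\in\pi_1(P_{\Kb})).
$$
The hypothesis on $\pi$ forces the center of $G$ to lie in $\ker\pi$.
Hence $\gamma\mapsto\pi(g_\gamma)$ is a continuous homomorphism $\pi_1(P)\to(\Z/p\Z)^d$ that extends $\pi\circ\varphi$.
It defines a geometrically connected cover $Y\to\PP^1_K$, branched at some of the original branch points.

Let $x$ generate an inertia group in $\pi_1(P)$ at a branch point of $Y$, and let $\gamma$ lie in the corresponding decomposition group.
Since $K$ contains all roots of unity, $\gamma$ commutes with $x$.
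Thus $g_\gamma$ commutes with $\varphi(x)$.
As $\pi(\varphi(x))\ne0$, the element $\pi(g_\gamma)$ is a multiple of $\pi(\varphi(x))$.
So $Y$ is a Scholz cover of rank $d$, and Theorem~\ref{thm scholz} applies to a smooth projective model of $H$.

\subsection{Reduction to two cases}\label{subsec reduction}

From now until the end of \S\ref{sec concentrated}, let $X$ and $K$ be as in Theorem~\ref{thm scholz}.
Denote the given Scholz cover by $\widetilde Y$ and its set of branch points by $\widetilde Z\subset\Kb$.
In any quotient of $\widetilde Y$, all points above $z\in\widetilde Z$ are rational over $K(z)$.
In particular, every quotient is again a Scholz cover.

\begin{lem}\label{lem cases}
There is a quotient $Y\to\PP^1_K$ of $\widetilde Y$, with group $A$ of rank at least $d-200$ and with branch set $Z$ of cardinality $b$, that satisfies one of the following conditions.
\begin{itemize}
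\item[{\rm(I)}] {\rm(Balanced case)} Each subgroup of order $p$ of $A$ is the inertia group of at most $b/50$ points of $Z$.
\item[{\rm(II)}] {\rm(Concentrated case)} $|\widetilde Z\setminus Z|\ge32b$.
\end{itemize}
\end{lem}

\begin{proof}
Start with $\widetilde Y$.
Whenever (I) fails, divide the current cover by a subgroup that violates it.
This lowers the rank by one and multiplies the number of branch points by less than $0.98$.
If the process does not stop before $200$ steps, then at that stage $b<0.98^{200}|\widetilde Z|<|\widetilde Z|/33$, which gives (II).
\end{proof}

Fix such a quotient.
Suitable generators of the inertia groups generate $A$ and have sum zero.
Therefore
\begin{equation}\label{eq b}
b\ge d-199>400 .
\end{equation}
Points of $Z$ that are conjugate over $K$ have the same inertia group.

The differentials of the cross-ratios of $Z$ span a Galois-stable subspace of $\Omega_{\Kb}$ of dimension $b-3$.
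It descends to $K$, and so defines a saturated subsheaf $\cF\subset\Omega_X$.

Choose a finite Galois extension $L/K$ containing $\widetilde Z$ and an open set $X^\circ\subset X$ whose complement has codimension at least two.
Let $\rho\colon X'\to X^\circ$ be the normalization in $L$.
By enlarging $L$ and shrinking $X^\circ$, we arrange the following.
\begin{itemize}
\item $X'$ is smooth, and $(\PP^1,Z)$ defines a dominant morphism $\mu\colon X'\to\Mb_{0,Z}$.
We write $\cC\to X'$ for the corresponding stable curve and $\Sigma\subset\cC$ for the sum of its marked sections.
\item $Y_L\to\PP^1_L$ extends to an admissible $A$-cover $q\colon\cY\to\cC$ (see \cite{HM,ACG}).
By Abhyankar's lemma, this only requires $L$ to be sufficiently ramified along finitely many divisors.
\item $\cF$, and the finitely many saturated sheaves $\cG_S$ defined in \S\ref{sec concentrated}, are subbundles of $\Omega_X$ on $X^\circ$.
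\end{itemize}
Put $\cL=\mu^*\Omega_{\Mb_{0,Z}}(\log\delta)$.
Its generic fiber is that of $\rho^*\cF$.

Let $U\subset X^\circ$ be a dense open set over which $\rho$ is \'etale, $\mu$ avoids the boundary, and the maps of line bundles in Lemmas~\ref{lem poles} and \ref{lem poles two} below are isomorphisms.
A \emph{test curve} is a morphism $f\colon\PP^1\to X^\circ$ that meets $U$ and has $f^*T_X$ globally generated.
Given $f$, let $C'$ be the normalization of $\PP^1\times_XX'$.
For a bundle or divisor on $X'$, we write $\deg$ for its degree on $C'$ divided by $[L:K]$.
We use the same symbol for objects on $X^\circ$ or $\Mb_{0,Z}$, after pulling them back.
Since $f^*T_X$ is globally generated,
\begin{equation}\label{eq nonpositive}
\text{every subbundle of $\Omega_{X^\circ}$ has $\deg\le0$.}
\end{equation}

\begin{prop}\label{prop key}
On every test curve, $\deg\delta=0$.
\end{prop}

Theorem~\ref{thm scholz} follows from this proposition.
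Indeed, $\deg\delta=0$ means that $\mu$ sends $C'$ into the affine variety $M_{0,Z}$, so $\mu$ is constant on each component of $C'$.
Thus the dominant rational map $X\dashrightarrow M_{0,Z}/{\rm Sym}(Z)$ is constant on test curves.
A general fiber $F$ of the maximal rationally connected fibration meets $U$, and $F\setminus X^\circ$ has codimension at least two in $F$.
If $\dim F>0$, two general points of $F$ therefore lie on a test curve.
Hence the map is constant on $F$, and ${\rm mrc}(X)\ge b-3\ge d-202$ by (\ref{eq b}).

\subsection{Degeneration along a prime divisor}\label{subsec local}

Let $E$ be a prime divisor of $X^\circ$ and $E'$ a prime divisor of $X'$ above it.
Let $R\subset R'$ be the strict henselizations of their local rings, and let $s$ be a uniformizer of $R$.
Then $R'=R[s^{1/N}]$ for some $N$.
The Galois group is generated by $\sigma\colon s^{1/N}\mapsto e^{2\pi i/N}s^{1/N}$.
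We normalize the valuation $v$ by $v(s)=1$.
For every nonzero $a\in\Frac R'$,
\begin{equation}\label{eq eigen}
\sigma(a)/a\equiv e^{2\pi i\,v(a)}\pmod{s^{1/N}}.
\end{equation}
Put $\Omega_R^{\log}=\Omega_R+R\,ds/s$.
The corresponding module for $R'$ is $\Omega_{R'}^{\log}=R'\otimes_R\Omega_R^{\log}$.

Let $T$ be the dual tree of the special fiber of $\cC_{R'}$.
We identify its vertices with the components of the fiber.
Each edge corresponds to a boundary divisor $\delta_I$.
Its \emph{thickness} $m_I\in\Q_{>0}$ is the valuation of the pullback of a local equation of $\delta_I$.

The automorphism $\sigma$ induces a permutation $\tau$ of $Z$.
It also acts on the special fiber, on $T$, and on the fiber $V$ of $\cL_{R'}$ at the closed point.
Let $\age(E)$ be the age of its action on $V$.
Taking residues along the boundary gives an equivariant exact sequence
\begin{equation}\label{eq V}
0\to\bigoplus_{\text{vertices }\xi}V_\xi\to V\to\bigoplus_{\text{edges}}(\text{a line})\to0 .
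\end{equation}
Here $V_\xi$ is the cotangent space to the moduli of the component $\xi$ with its special points, that is, its nodes and marked points.

\begin{df}
The divisor $E$ is \emph{good} if $\tau=1$ and $T$ has no edge.
It is \emph{critical} if it is not good and $\age(E)<1$.
\end{df}

These notions do not depend on $E'$, as $L/K$ is Galois.

\begin{lem}\label{lem critical}
Let $E$ be critical.
Then $T$ has at least one edge, and one of the following holds.
\begin{itemize}
\item[{\rm(A)}] Some edge has $|I|\ge b/8$ and $m_I\ge1/12$.
\item[{\rm(B)}] There is a component $\xi$ on which $\sigma$ acts trivially, with the following property.
For each edge at $\xi$, the set $I$ can be taken on the side away from $\xi$.
If $n$ is the order of $\sigma$ on the component at the other end of the edge, then $n\le4$, $m_I\in\frac1n\Z$, and $I$ contains $n$ points with the same inertia group.
\end{itemize}
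\end{lem}

\begin{proof}
We first make three observations.

(i) Suppose that $\sigma$ preserves a component $\xi$ and acts on it with order $n>1$.
At most two points of $\xi$ are fixed, so the special points include $h\ge1$ free orbits.
The dual of $V_\xi$ is the cokernel of the injection $H^0(\xi,T_\xi)\to\bigoplus_xT_x\xi$, where $x$ runs over the special points.
The eigenvalues on $H^0(\xi,T_\xi)$ are $1,\zeta,\zeta^{-1}$ with $\zeta$ of order $n$, and each free orbit contributes a regular representation of $\Z/n\Z$.
Thus the age on $V_\xi$ is at least $h(n-1)/2-1$.
Since $E$ is critical, $h(n-1)\le3$.
Hence $n\le4$, and $\xi$ has at most $hn+2\le8$ special points.

(ii) Consider an edge at a $\sigma$-fixed vertex, with $j$ marked points beyond it.
This edge and the subtree beyond it contribute $j-1$ dimensions to (\ref{eq V}).
If $\sigma$ moves the edge, then $\age(E)\ge(j-1)/2$ by (\ref{eq induced}).
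Hence the edge is fixed when $j\ge3$.

(iii) Suppose that $\sigma$ preserves both ends of an edge and acts on them with orders $n$ and $n'$.
The conormal line of $\delta_I$ is the tensor product of the cotangent lines of the two branches of the node.
So $\sigma$ acts on it with order dividing ${\rm lcm}(n,n')$.
By (\ref{eq eigen}), ${\rm lcm}(n,n')\,m_I$ is an integer.

Now orient each edge of $T$ towards the side with more marked points.
If no edge is a tie, let $\xi$ be the unique sink.
Otherwise exactly one edge is a tie, and we let $\xi$ be one of its ends.
In the latter case $\sigma$ cannot exchange the two sides, since each contributes $b/2-2\ge2$ dimensions to (\ref{eq V}).
In both cases $\xi$ is $\sigma$-fixed, and at most $b/2$ marked points lie beyond each edge at $\xi$.

Suppose that $\sigma$ acts nontrivially on $\xi$.
By (i), at least $b/8$ marked points lie beyond some edge at $\xi$.
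This edge is fixed by (ii), and $12m_I\in\Z$ by (i) and (iii).
This is (A).

Suppose that $\sigma$ acts trivially on $\xi$.
Since $E$ is not good, there is an edge at $\xi$.
Every such edge is fixed, and (i) and (iii) give $n\le4$ and $m_I\in\frac1n\Z$.
If $n>1$, the component at its other end has a free orbit of special points.
So $I$ contains a $\tau$-orbit with at least $n$ elements, and these have the same inertia group.
This is (B).
\end{proof}

In particular, there are only finitely many critical divisors.
Let $B$ be their sum.

\begin{lem}\label{lem poles}
The module $\cL_{R'}$ has a basis $\theta_1,\dots,\theta_{b-3}$ with $\theta_j\in s^{a_j}\Omega^{\log}_{R'}$ and $\sum a_j=\age(E)$.
If $E$ is good, it has a basis contained in $\Omega_R$.
Consequently, the identification of generic fibers extends to a morphism
$$
\det\cL\to\rho^*\bigl((\det\cF)(B)\bigr).
$$
\end{lem}

\begin{proof}
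Logarithmic forms pull back to logarithmic forms, so $\cL_{R'}\subset\Omega_{R'}^{\log}$.
By averaging, lift an eigenbasis of $V$ to a basis of $\cL_{R'}$ with $\sigma\theta_j=e^{2\pi ia_j}\theta_j$ and $0\le a_j<1$.
The module $\Omega^{\log}_{R'}$ has a $\sigma$-invariant basis.
By (\ref{eq eigen}), the coordinates of $\theta_j$ in that basis have valuation at least $a_j$.
This proves the first assertion.
If $E$ is good, then $\mu$ comes from a morphism $\Spec R\to M_{0,Z}$, which proves the second.

For the last assertion, note that $\bigwedge^n\Omega_R^{\log}\subset s^{-1}\bigwedge^n\Omega_R$ for all $n$, and that $\det\cF_R$ is a direct summand of $\bigwedge^{b-3}\Omega_R$.
Thus a generator of $\det\cL_{R'}$ has valuation at least $\age(E)-1$ with respect to $\det\cF$, and at least $0$ when $E$ is good.
So this valuation is at least $-1$, and it is nonnegative unless $E$ is critical.
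\end{proof}

The Scholz condition restricts the simplest degenerations as follows.

\begin{lem}\label{lem scholz}
Suppose that $\tau=1$.
\begin{itemize}
\item[{\rm(i)}] If $T$ has exactly one edge, and its set $I=\{z,z'\}$ consists of two points with different inertia groups, then $m_I\in p\Z$.
\item[{\rm(ii)}] If $E$ is good, then $Y_{\Frac R}$ is the generic fiber of the pullback, under a morphism $\Spec R\to M^\circ$, of a smooth family of $A$-covers $\cY^\circ\to M^\circ$ over an open subset $M^\circ\subset M_{0,Z}$.
\end{itemize}
\end{lem}

\begin{proof}
All points of $Z$ are rational over $\Frac R$.
Choose three of them, outside $I$ in case (i), and a coordinate $t$ that takes general constant values at these three points.
Then $Z\subset R$.
All differences of points of $Z$ are units, except that $v(z-z')=m_I$ in case (i).

The cyclic subcover attached to a character $\chi$ of $A$ has an equation
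$$
y_\chi^p=c_\chi\prod_{w\in Z}(t-w)^{a_{\chi,w}},\qquad 0\le a_{\chi,w}<p .
$$
Here $a_{\chi,w}=0$ exactly when $\chi$ is trivial on the inertia group at $w$.
In that case the fiber above $w$ is rational, so the value of the right-hand side at $t=w$ is a $p$th power in $\Frac R$.

(i) Choose $w\in Z$ such that the inertia groups at $z,z',w$ are independent.
Choose $\chi$ trivial on those at $z$ and $w$, and nontrivial on that at $z'$.
Evaluation at $w$ gives $p\mid v(c_\chi)$.
Evaluation at $z$ then gives $p\mid a_{\chi,z'}m_I$, so $p\mid m_I$.

(ii) The characters with $p\mid v(c_\chi)$ form a subgroup.
By evaluation as above, it contains the annihilator of each inertia group.
Two different inertia groups occur, so it contains every character.
As $R$ is strictly henselian, we may take all $c_\chi$ equal to $1$.
The resulting equations define the required family over the open set of $M_{0,Z}$ where no marked point has $t=\infty$.
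\end{proof}

\section{The balanced case}\label{sec balanced}

\subsection{A boundary expression for the logarithmic canonical class}

Assume condition (I) of Lemma~\ref{lem cases}.
We bound $\psi-\delta$ from below by a boundary divisor that gives extra weight to collisions of points with the same inertia group.

\begin{lem}\label{lem weights}
There are real numbers $c(I)$ such that $\deg(\psi-\delta)\ge\sum_Ic(I)\deg\delta_I$ on every test curve, and such that the following hold.
\begin{itemize}
\item[{\rm(i)}] $c(I)>0.8$ for every $I$, and $c(I)>1$ if $|I|\ge3$.
\item[{\rm(ii)}] If $2\le n\le4$ and $I$ contains $n$ points with the same inertia group, then $c(I)>n$.
\item[{\rm(iii)}] If $|I|\ge b/8$, then $c(I)>12$.
\end{itemize}
\end{lem}

\begin{proof}
Take orthonormal vectors indexed by the subgroups of order $p$ of $A$.
For $z\in Z$, let $u_z$ be the vector of its inertia group.
Put $\bar u=b^{-1}\sum_zu_z$ and $\alpha_z=u_z-\bar u$.
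By (I), we have $0\le u_z\cdot\bar u\le1/50$.
Hence $|\bar u|^2\le1/50$ and $|\alpha_z|^2\le1.02$.

Put $Q(I)=|\sum_{z\in I}\alpha_z|^2$.
By Lemma~\ref{lem relations} and the nefness of the $\psi_z$,
$$
1.02\deg\psi\ge\sum_IQ(I)\deg\delta_I .
$$
Since $0.65\cdot1.02<2/3$, the required inequality holds with
$$
c(I)=\tfrac13\,\ell(|I|)+0.65\,Q(I)-1 .
$$

Write $j=|I|$.
If $j\ge16$, then $c(I)>4$ by (\ref{eq ell}).
If $j\ge b/8$, then $c(I)>12$ for the same reason.

Suppose that $j\le15$ and that $I$ contains $n\ge1$ points with the same inertia group.
Then
$$
Q(I)\ge\Bigl|\sum_{z\in I}u_z\Bigr|^2-2j\sum_{z\in I}u_z\cdot\bar u\ge j+n(n-1)-\frac{j^2}{25}.
$$
Together with (\ref{eq ell}), this gives
$$
c(I)\ge g(j)+0.65\,n(n-1),\qquad g(j)=0.97\,j-0.026\,j^2-1 .
$$
The function $g$ is increasing on $[2,15]$, with $g(2)=0.836$ and $g(3)=1.676$.
This proves (i).
For $n=2,3,4$, the right-hand side is at least $2.136$, $4.736$, $8.636$ respectively, which proves (ii).
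\end{proof}

\subsection{Proof of Proposition \ref{prop key} in the balanced case}

We claim that along every critical divisor $E$,
\begin{equation}\label{eq local balanced}
\sum_{\text{edges of }T}c(I)\,m_I>1 .
\end{equation}
All terms are positive.
In case (A) of Lemma~\ref{lem critical}, the claim follows from Lemma~\ref{lem weights}(iii).

In case (B), consider the edges at $\xi$.
If one of them has $n\ge2$, then its term exceeds $1$ by Lemma~\ref{lem weights}(ii).
If one has $n=1$ and $|I|\ge3$, then its term exceeds $1$ by Lemma~\ref{lem weights}(i).
If one has $n=1$ and $I$ consists of two points with the same inertia group, then Lemma~\ref{lem weights}(ii) applies again.

We may therefore suppose that every edge at $\xi$ has $n=1$ and cuts off two points with different inertia groups.
Then these are all the edges of $T$, their thicknesses are integers, and $\tau=1$.
If there are at least two edges, the sum exceeds $1.6$.
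If there is only one, then $m_I\ge p\ge2$ by Lemma~\ref{lem scholz}(i), and again the sum exceeds $1.6$.
This proves (\ref{eq local balanced}).

It follows that the real divisor
$$
\Delta=\sum_Ic(I)\,\mu^*\delta_I-\rho^*B
$$
on $X'$ is effective, with support $\mu^{-1}(\delta)$.
On a test curve, (\ref{eq nonpositive}), Lemma~\ref{lem poles} and Lemma~\ref{lem weights} give
$$
0\ge\deg\cF\ge\deg(\psi-\delta)-\deg B\ge\deg\Delta .
$$
No component of $C'$ maps into the support of $\Delta$.
Hence $C'$ does not meet this support, and $\deg\delta=0$.

\section{The concentrated case}\label{sec concentrated}

Now assume condition (II) of Lemma~\ref{lem cases}.
In this case we have no control over the distribution of the inertia groups on $Z$.
Instead, the many points of $\widetilde Z\setminus Z$ lift to $Y$, and we use them to enlarge $\cF$ by a part of the Hodge bundle.

\subsection{The Hodge bundle}

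Let $\cE$ be the direct image of $\omega_{\cY/X'}$ on $X'$.
It decomposes as $\cE=\bigoplus_\chi\cE_\chi$ over the characters of $A$.
For nontrivial $\chi$, the $\chi$-part of the first cohomology of a smooth fiber has dimension $b_\chi-2$, where $b_\chi\le b$ is the number of points at which $\chi$ is ramified.
For trivial $\chi$ it is zero.
So every $\cE_\chi$ has rank less than $b$.
For a set $S$ of characters, put $\cE_S=\bigoplus_{\chi\in S}\cE_\chi$.

\begin{lem}\label{lem hodge}
For every test curve there is a set $S$ of $32$ characters such that $\deg\cE_S\ge2\deg(\psi-\delta)$.
\end{lem}

\begin{proof}
Restrict the families to $C'$ and divide all intersection numbers by $[L:K]$.
We use Noether's formula for a family of nodal curves: twelve times the degree of the Hodge bundle equals the self-intersection of the relative dualizing sheaf plus the total thickness of the nodes.

For $\cC$ it gives $\omega_{\cC}^2=-\deg\delta$.
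We also have $\omega_\cC\cdot\Sigma=-\Sigma^2=\deg\psi$.
The Riemann--Hurwitz formula for an admissible cover reads $\omega_\cY=q^*(\omega_\cC+(1-1/p)\Sigma)$, so
$$
\omega_\cY^2=|A|\bigl((1-p^{-2})\deg\psi-\deg\delta\bigr).
$$
Above a node of thickness $m$ there are $|A|/e$ nodes of thickness $m/e$, where $e\in\{1,p\}$.
So the nodes of $\cY$ have total thickness at least $|A|p^{-2}\deg\delta$.
Hence
$$
12\deg\cE\ge|A|\,(1-p^{-2})\deg(\psi-\delta).
$$
By Lemma~\ref{lem relations}, $\deg(\psi-\delta)\ge0$.
The average of $\deg\cE_\chi$ over all characters is therefore at least $\deg(\psi-\delta)/16$.
Take the $32$ characters of largest degree.
\end{proof}

\subsection{Differential forms attached to the split points}

The points of $\widetilde Z\setminus Z$ split completely in $Y$.
Above each closed point of $\PP^1_K$ in this set, choose one closed point of $Y$.
We obtain a $K$-rational divisor $D=x_1+\dots+x_M$, with $M\ge32b$, whose geometric points map bijectively onto $\widetilde Z\setminus Z$.

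Let $k\subset\Kb$ be the algebraic closure of the field generated over $\C$ by the cross-ratios of $Z$.
Then $\Omega_{\Kb/k}=\Omega_{\Kb}/\cF_{\Kb}$.
Let $t$ be a coordinate that takes constant values at three points of $Z$.
The field $k(t)$ does not depend on the choice of $t$, so it is stable under $\Gal(\Kb/K)$.
The branch points of $Y$ are $k$-rational in this coordinate.
Hence $Y_{\Kb}$ has a model $Y_k$ over $k$, whose function field is the algebraic closure of $k(t)$ in $\Kb(Y)$.
This model is also Galois-stable.

Regard the $x_i$ as morphisms $\Spec\Kb\to Y_k$.
The map $\omega\mapsto\sum_ix_i^*\omega$ extends linearly to a map
$$
H^0(Y_k,\Omega_{Y_k/k})\otimes_k\Kb\to\Omega_{\Kb/k}.
$$
It is Galois-equivariant because $D$ is $K$-rational.
It therefore descends to a $K$-linear map
$$
\beta\colon H^0(Y,\Omega_{Y/K})\to\Omega_K/\cF_K .
$$

\begin{lem}\label{lem injective}
For every set $S$ of $32$ characters, $\beta$ is injective on the sum $W_S$ of the corresponding eigenspaces.
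\end{lem}

\begin{proof}
The points of $\widetilde Z$ are algebraically independent over $\C$, so $t(x_1),\dots,t(x_M)$ are algebraically independent over $k$.
Their differentials are thus linearly independent in $\Omega_{\Kb/k}$.
Hence $\beta(\omega)=0$ implies that $\omega$ vanishes at every $x_i$.

The space $W_S\otimes_K\Kb$ is defined over $k$ and has dimension at most $M$.
Moreover, $(x_1,\dots,x_M)$ is a generic point of $Y_k^M$.
Since $M$ general points impose $\dim W_S$ independent conditions on this space, $\omega=0$.
\end{proof}

Let $\cG_S\subset\Omega_X$ be the saturated subsheaf whose generic fiber is the inverse image of $\beta(W_S)$ in $\Omega_K$.
By Lemma~\ref{lem injective}, that fiber is an extension of $W_S$ by $\cF_K$.

\begin{lem}\label{lem poles two}
The resulting identification of generic fibers extends to a morphism
$$
\det\cL\otimes\det\cE_S\to\rho^*\bigl((\det\cG_S)(B)\bigr).
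$$
\end{lem}

\begin{proof}
Fix $E$ and $E'$ as in \S\ref{subsec local}.
Each $x_i$ is rational over $L$, so it extends to a section of $\cY_{R'}$.
Let $z_i=q\circ x_i$.

First we show that, for $\omega\in\cE_{R'}$, the class $\beta(\omega)$ has a representative in $\Omega^{\log}_{R'}$.
Since $\omega_\cY\subset q^*\omega_\cC(\Sigma)$, the value of $\omega$ along $x_i$ lies in $z_i^*\omega_\cC(\Sigma)$.
Regard $z_i$ as a morphism from $\Spec R'$ to the universal curve $\Mb_{0,Z\sqcup\{*\}}$.
It sends the generic point to the interior.
The relative logarithmic cotangent bundle of $\Mb_{0,Z\sqcup\{*\}}\to\Mb_{0,Z}$ is the relative dualizing sheaf twisted by the marked sections.
So the value of $\omega$ lifts to the pullback of the logarithmic cotangent bundle of $\Mb_{0,Z\sqcup\{*\}}$.
The image of this lift in $\Omega_{R'}^{\log}$ represents $x_i^*\omega$ modulo $\cF$.
We sum these representatives over $i$.

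Now take the exterior product of such representatives, for a basis of $(\cE_S)_{R'}$, with the basis $\theta_j$ of Lemma~\ref{lem poles}.
As in the proof of that lemma, the product has valuation at least $\age(E)-1$ with respect to $\det\cG_S$.
This is the required bound unless $E$ is good.

Suppose that $E$ is good, and use the smooth family $\cY^\circ\to M^\circ$ of Lemma~\ref{lem scholz}(ii).
Then $(\cE_S)_{R'}$ has a basis defined over $R$.
Let $\omega$ be a member of this basis.
Its value along $x_i\colon\Spec R'\to\cY^\circ$ lies in $x_i^*\Omega_{\cY^\circ/M^\circ}$, and lifts to $x_i^*\Omega_{\cY^\circ}$.
Hence $\beta(\omega)$ has a representative in $\Omega_{R'}$, without a pole.
Since $\beta(\omega)$ is $\sigma$-invariant, averaging gives a representative in $(\Omega_{R'})^\sigma=\Omega_R$.
By Lemma~\ref{lem poles}, the basis of $\cL_{R'}$ can be taken in $\Omega_R$ as well.
Thus the exterior product has nonnegative valuation.
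\end{proof}

\subsection{Proof of Proposition \ref{prop key} in the concentrated case}

Consider the divisor
$$
\Delta=3\sum_I\bigl(\ell(|I|)-1\bigr)\mu^*\delta_I-\rho^*B .
$$
All the numbers $\ell(|I|)-1$ are positive.
Let $E$ be critical.
In case (A) of Lemma~\ref{lem critical}, some edge has $(\ell(|I|)-1)m_I>42/12$ by (\ref{eq ell}).
In case (B), some edge has $m_I\ge1/n$ and $|I|\ge\max(2,n)$ with $n\le4$, so
$$
\bigl(\ell(|I|)-1\bigr)m_I\ge\frac{0.96\max(2,n)-1}{n}\ge0.46>\frac13 .
$$
Therefore $\Delta$ is effective, with support $\mu^{-1}(\delta)$.

Given a test curve, choose $S$ as in Lemma~\ref{lem hodge}.
By (\ref{eq nonpositive}) and Lemmas~\ref{lem poles two} and \ref{lem relations},
$$
0\ge\deg\cG_S\ge\deg(\psi-\delta)+\deg\cE_S-\deg B\ge3\deg(\psi-\delta)-\deg B=\deg\Delta .
$$
As before, $C'$ does not meet the support of $\Delta$, so $\deg\delta=0$.
Proposition~\ref{prop key} is now proved in both cases, and with it Theorems~\ref{thm scholz} and \ref{thm group}.

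\section{Examples}\label{sec examples}

\subsection{Groups of class two}

\begin{eg}
Let $G=\F_{p^d}\times\F_{p^d}$ with the product
$$
(x,u)(y,w)=(x+y,\ u+w+xy^p).
$$
For $p=2$ and odd $d>1$, this is one of Higman's Suzuki $2$-groups \cite{Higman}.
The two elements on the left commute exactly when $xy^p=x^py$, that is, when $x$ and $y$ are linearly dependent over $\F_p$.
So every abelian subgroup has cyclic image under the first projection $G\to\F_{p^d}$.
For $d=600$ the group has order $p^{1200}$ and class two, which proves Corollary~\ref{cor class two}.
\end{eg}

\begin{eg}\label{eg generic}
Let $F$ be a free group of rank $d\ge600$, and put $F_2=F^p[F,F]$ and $F_3=F_2^p[F,F_2]$.
The commutator embeds $\bigwedge^2(F/F_2)$ in the $\F_p$-vector space $F_2/F_3$, which has dimension $d(d+1)/2$.
For a subspace $N\subset F_2/F_3$, put $G_N=(F/F_3)/N$.
The surjection $G_N\to F/F_2$ satisfies the hypothesis of Theorem~\ref{thm group} unless $N$ contains a nonzero element of the form $x\wedge y$.

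There are fewer than $p^{2d}$ such elements, and each lies in a proportion at most $p^{-c}$ of the subspaces of codimension $c$.
So for $3d\le c\le d(d+1)/2$, all but a proportion $p^{-d}$ of the subspaces of codimension $c$ give a group with no rationally connected Hurwitz variety.
The same conclusion holds for every finite group that has $F/F_3$ as a quotient.
\end{eg}

\subsection{Covers of rank two}

\begin{eg}\label{eg rank two}
Let $z_1,\dots,z_4$ be independent variables, and put
$$
f_1=\frac{(t-z_1)(z_3-z_2)}{(t-z_2)(z_3-z_1)},\qquad
f_2=\frac{(t-z_3)(z_1-z_4)}{(t-z_4)(z_1-z_3)} .
$$
Then $f_1(z_3)=f_2(z_1)=1$, while $f_1(z_4)=f_2(z_2)$ is a cross-ratio $\lambda$ of the four points.
Hence the $p$th roots of $f_1$ and $f_2$ define a Scholz cover of rank two over the rational function field $\C(z_1,z_2,z_3,\lambda^{1/p})$.
Its branch points are algebraically independent.
Some lower bound on the rank is therefore necessary in order to exclude rational parameter spaces.
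\end{eg}

\medskip
\noindent{\bf Questions.}
(1) For a given $p$, what is the least $d$ for which no Scholz cover of rank $d$ over the function field of a rationally connected variety has algebraically independent branch points?
It lies between $3$ and $600$.

\noindent
(2) For fixed $r$ and sufficiently large $d$, do the Hurwitz varieties of $G$ still fail to be rationally connected if abelian subgroups are only assumed to have images of rank at most $r$ in $(\Z/p\Z)^d$?

\noindent
(3) Does every finite $p$-group have a Hurwitz variety whose rational points over some number field are Zariski dense?
In the concentrated case our obstruction comes from a family of Jacobians, and it does not appear to rule this out.

\end{document}
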